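\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\TT{\mathbb{T}}
\def\Q{\mathcal{Q}}
\def\D{\mathcal{D}}
\def\G{\mathcal{G}}
\def\B{\mathcal{B}}
\def\C{\mathcal{C}}
\def\M{\mathcal{M}}
\def\cN{\mathcal{N}}
\def\ep{\epsilon}
\newcommand{\av}[2]{\langle #1\rangle_{#2}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Dil}{Dil}

\newtheorem{lemma}{Lemma}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{obs}[lemma]{Observation}
\newtheorem{prop}{Proposition}
\newtheorem*{conj}{Conjecture}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{modelthm}{Model Theorem}
\newtheorem*{mainprop}{Main Proposition}
\newtheorem*{lemA}{Lemma A}
\newtheorem*{lemB}{Lemma B}

\begin{document}
\title[The Polynomial Carleson operator via convexity]
{The Polynomial Carleson operator via martingales and convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}
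\keywords{Carleson's Theorem, polynomial modulations, martingale transforms.}
\subjclass[2020]{42A20, 42B20, 60G46.}

\begin{abstract}
We give a short proof of Lie's theorem that the Polynomial Carleson operator
is bounded on $L^p$ for $1<p<\infty$. It applies to H\"older continuous
convolution kernels in any dimension.

There are two ideas: i) the singular integral is written as an average of
martingale transforms, so that only the means of $e^{iQ}f$ over nested cubes
matter, and ii) each mean is split into radial layers. For a fixed phase, a
layer is estimated by a telescoping convexity inequality. This replaces the
tree constructions of the earlier proofs.
\end{abstract}

\maketitle

\section{\bf Introduction}

E. Stein asked whether Carleson's maximal inequality survives when linear
phases are replaced by polynomial ones.

\begin{conj}[\cite{St}, \cite{SW}]
Fix $d,n\geq 1$, and write $\Q$ for the space of real polynomials of degree at
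most $d$ in $n$ variables. If $G\in\{\TT,\R\}$ and $K$ is a
Calder\'on--Zygmund kernel on $G^n$, then
$$C_{d,n}f(x):=\sup_{Q\in\Q}\Big|\int_{G^n}e^{iQ(y)}K(y)f(x-y)\,dy\Big|$$
defines a bounded operator on $L^p(G^n)$ whenever $1<p<\infty$.
\end{conj}

Here a \emph{Calder\'on--Zygmund kernel} on $\R^n$ is a constant multiple of a
function $K$ that satisfies, for some $0<\tau\leq1$,
\begin{equation}\label{CZ}
|K(y)|\leq\frac1{|y|^{n}},\qquad
|K(y+z)-K(y)|\leq\frac{|z|^\tau}{|y|^{n+\tau}},\qquad
\Big|\int_{\alpha<|y|<\beta}K\Big|\leq1
\end{equation}
for $2|z|\leq|y|$ and $0<\alpha<\beta<\infty$. We identify $\TT^n$ with
$U:=[-\frac12,\frac12)^n$. A kernel on $\TT^n$ is the restriction to $U$ of a
kernel on $\R^n$, plus a bounded function. The basic examples are $1/y$ on $\R$
and $\cot\pi y$ on $\TT$. The integral in the conjecture is a limit of
truncations, so $C_{d,n}f$ is dominated by
$$C^*_{d,n}f(x):=\sup_{Q\in\Q}\ \sup_{0<\alpha<\beta<\infty}
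\Big|\int_{\{y\in G^n:\ \alpha<|y|<\beta\}}e^{iQ(y)}K(y)f(x-y)\,dy\Big|.$$

\begin{mainthm}
The conjecture is true for $n=1$, and in fact for every $n$. Moreover,
$\|C^*_{d,n}f\|_{L^p(G^n)}\lesssim\|f\|_{L^p(G^n)}$ for $1<p<\infty$.
\end{mainthm}

The result is due to Lie \cite{Lie} in dimension one and to Zorin-Kranich
\cite{ZK} in the generality just stated. Our contribution is the proof. It
quotes three facts: the Hardy--Littlewood maximal theorem, Marcinkiewicz
interpolation, and van der Corput's estimate for polynomial phases.

\subsection{Historical background and motivation}

For $d=n=1$ and the Hilbert kernel, the conjecture is the theorem of Carleson
\cite{Ca} and Hunt \cite{Hu} behind the almost everywhere convergence of
Fourier series. Other proofs were found by Fefferman \cite{Fe} and by Lacey and
Thiele \cite{LT}. Sj\"olin \cite{Sj} treated linear phases in higher
dimensions. Stein \cite{St} and Stein and Wainger \cite{SW} treated phases
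without a linear term.

Lie obtained the weak $L^2$ bound for $C_{2,1}$ in \cite{Lieq}, and all $L^p$
bounds for $C_{d,1}$ in \cite{Lie}. His argument extends Fefferman's to curved
tiles, which are sorted by mass into trees, rows and forests. Zorin-Kranich
\cite{ZK} simplified and generalized this method, and Becker, van Doorn,
Jamneshan, Srivastava and Thiele \cite{BDJST} carried it to doubling metric
measure spaces.

\subsection{Recent results}\label{recent}

The closest work, and the simplest earlier proof that we know, is that of
Fragkos and Krause \cite{FK1}. They prove variational estimates on $\Z^n$ and
$\R^n$ that imply the Main Theorem, and in \cite{FK2} they give a short version
for $d=n=1$. Their plan is as follows:
\begin{itemize}
\item sort by the size $\delta$ of the local correlations of $f$ with phases;
\item select, from large scales to small, a list of representative phases
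whose total weight is polynomial in $1/\delta$;
\item replace an arbitrary phase by a representative at the smaller scales;
\item for each representative, prove a bound of order $\delta^{1/2}$ with
exponential tails.
\end{itemize}
We follow the same plan and claim no credit for it. Sorting by single local
coefficients goes back to \cite{Ca}; see also \cite{De} for the Walsh case and
Di Plinio \cite{DP} for UMD-valued functions.

The analytic core of \cite{FK1} and \cite{FK2} is the last item. For each point
and phase, the scales are cut into intervals on which the correlations are
small. To handle such an interval, one runs a recursive stopping time on light
and heavy cubes in shifted grids, proves a packing estimate for it, and replaces
the function by a bounded one on each selected cube. One then estimates the
replacement error, applies the $L^\infty\to BMO$ theory of the unmodulated
operator, and removes an exceptional set for each representative. None of
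these steps occurs below.

\subsection{Insights in our proof}

Two ideas take their place.

\smallskip
\noindent i) \emph{Martingale transforms may be modulated.} A singular integral
is an average of dyadic model operators. This is due to Petermichl \cite{Pe}
for the Hilbert transform and to Hyt\"onen \cite{Hy} in general; see also Figiel
\cite{Fi}. We apply such a formula to $e^{iQ}f$ and move the supremum in $Q$
inside the average. The model operators see only the means
$u_I(Q)=\frac1{|I|}\int_Ie^{iQ}f$, and they have no tails. We prove the formula
that we need; for $K(y)=1/y$ this takes a few lines.

\smallskip
\noindent ii) \emph{We decompose the values of the means.} Each complex number
$u_I(Q)$ is written as a sum of layers $\phi_\delta(u_I(Q))$, where
$\phi_\delta$ is the difference of the projections onto the discs of radii
$2\delta$ and $\delta$. A layer is Lipschitz, it vanishes unless
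$|u_I(Q)|>\delta$, and by convexity its squared increments satisfy a Carleson
condition with constant $O(\delta)$ over \emph{all} scales. So we never need to
know at which scales the means are small. The convexity inequality is a
relative of Tanaka's formula and of Burkholder's bound for the stopped square
function \cite{Bu}. We have not seen it used for Carleson operators.

\subsection{Structure of the paper}

\begin{itemize}
\item Section \ref{Not} defines the model operators and states their bound.
\item Section \ref{Disc} deduces the Main Theorem from that bound. For the
kernels $1/y$ and $\cot\pi y$ treated in \cite{Lie}, one may skip Section
\ref{genker} and take $b=3$ throughout.
\item Section \ref{Pf} introduces the layers and the Main Proposition.
\item Section \ref{Red} reduces the Main Proposition to Propositions \ref{one}
and \ref{list}, which are proved in Section \ref{Props}.
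\item Section \ref{Rem} contains remarks, and the Appendix records two
classical lemmas.
\end{itemize}

\section{\bf Notations and construction of the model operators}\label{Not}

Cubes are half-open and parallel to the axes. A cube $I$ has center $c(I)$ and
side $\ell(I)$, and $\av fI:=|I|^{-1}\int_If$. We write $M$ for the
Hardy--Littlewood maximal operator, $p':=p/(p-1)$, and
$\Dil_\ell\psi:=\ell^{-n}\psi(\cdot/\ell)$.

Fix an integer $b\geq2$, the \emph{base}. A cube $I$ splits into $b^n$ congruent
\emph{children}, which form the set $\ch(I)$. If $J\in\ch(I)$ we write
$\hat J:=I$. Implicit constants may depend on $d,n,p,K$ and on the auxiliary
exponents $\ep,r$. They never depend on $b$, on the level $\delta$, on the cubes
and blocks, or on $f$. All suprema can be taken over countable sets, so they are
measurable.

\begin{definition}[\textsf{Block}]
A block of base $b$ on a cube $I$ is a function $k(x,y)$ that vanishes outside
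$I\times I$, is constant on $J\times J'$ for all $J,J'\in\ch(I)$, and satisfies
$$|k|\leq|I|^{-1},\qquad\int k(x,y)\,dx=0,\qquad\int k(x,y)\,dy=0.$$
\end{definition}

\begin{definition}[\textsf{Model operator}]
Let $\D$ consist of a cube $I_0$ and its descendants down to some generation.
For each $I\in\D$ outside the last generation, let $S_I$ be an integral operator
whose kernel is a block on $I$. In the last generation set $S_I:=0$ and
$\ch(I):=\emptyset$. The model operator is
$$S_*f(x):=\sup_{Q\in\Q}\ \sup_{\alpha<\beta}\,
\Big|\sum_{I\in\D,\ \alpha<\ell(I)\leq\beta}S_I(e^{iQ}f)(x)\Big|.$$
\end{definition}

The sums $\sum S_I$ are martingale transforms by matrices, as in \cite{Ja}.

\begin{obs}\label{blockobs}
For $J\in\ch(I)$, the function $S_I\chi_J$ has integral zero and is constant on
the children of $I$. Also, since $S_I\chi_I=0$,
\begin{equation}\label{block}
S_Ih=\sum_{J\in\ch(I)}\big(\av hJ-\av hI\big)\,S_I\chi_J,
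\qquad|S_I\chi_J|\leq\frac{|J|}{|I|}\,\chi_I.
\end{equation}
\end{obs}

\begin{modelthm}
If $1<p<\infty$ and $\ep>0$, then $\|S_*f\|_p\lesssim b^\ep\|f\|_{L^p(I_0)}$.
\end{modelthm}

\section{\bf Discretization}\label{Disc}

In this section we assume the Model Theorem and deduce the Main Theorem.

It suffices to treat $\R^n$. Indeed, on $\TT^n$ the bounded part of the kernel
and the region $|y|\geq\frac12$ contribute $O(\|f\|_{L^1(\TT^n)})$. For $x\in U$,
the rest is dominated by the Euclidean operator applied to
$f\chi_{[-1,1]^n}$, with $f$ extended periodically.

On $\R^n$, the polynomial $Q(x-\cdot)$ runs through $\Q$ when $Q$ does. Hence
$$C^*_{d,n}f=\sup_{Q\in\Q}\ \sup_{\alpha<\beta}
\big|(K\chi_{\{\alpha<|\cdot|<\beta\}})*(e^{iQ}f)\big|.$$
For a sequence $(\psi_s)_{s\in\Z}$ of bounded, compactly supported kernels, put
$$\C[\psi_s]f:=\sup_{Q\in\Q}\ \sup_{s_1\leq s_2}
\Big|\sum_{s=s_1}^{s_2}\psi_s*(e^{iQ}f)\Big|.$$

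\subsection{Averaging over translations}

For a bounded function $k$ supported in $U\times U$, let
$k^\flat(z):=\int k(y+z,y)\,dy$.

\begin{lemma}[\textsf{Averaged blocks}]\label{aver}
Let $k_s$, $s\in\Z$, be blocks of base $b$ on $U$, and let $\ell_s=\lambda b^s$
with $\lambda>0$. Then, uniformly in $\lambda$,
$$\big\|\C[\Dil_{\ell_s}k_s^\flat]f\big\|_p\lesssim b^\ep\|f\|_p.$$
\end{lemma}

\begin{proof}
By monotone convergence we may restrict to $|s|\leq N$. For
$t\in[0,\ell_N)^n$, let $\D_s(t)$ consist of the cubes
$t+\ell_s(\nu+[0,1)^n)$, $\nu\in\Z^n$. On $I\in\D_s(t)$ place the block
$$k_I(x,y):=\ell_s^{-n}\,k_s\Big(\frac{x-c(I)}{\ell_s},\frac{y-c(I)}{\ell_s}\Big).$$
The mean over $t$ of $\sum_{I\in\D_s(t)}k_I(x,y)$ equals
$$\ell_s^{-2n}\int_{\R^n}k_s\Big(\frac{x-c}{\ell_s},\frac{y-c}{\ell_s}\Big)\,dc
=\Dil_{\ell_s}k_s^\flat(x-y).$$
For fixed $t$, the blocks define a model operator on each of the disjoint cubes
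of $\D_N(t)$. The sum $S^t_*$ of these operators has norm $O(b^\ep)$ on
$L^p(\R^n)$. The function to be estimated is at most the mean of $S_*^tf$ over
$t$, so Minkowski's inequality applies.
\end{proof}

\subsection{The Hilbert kernel}

Let $n=1$ and $b=3$, and let $U_0,U_1,U_2$ be the thirds of $U$ from left to
right. Define a block $k$ on $U$ by letting its value on $U_\mu\times U_\nu$ be
the element of $\{0,1,-1\}$ congruent to $\mu-\nu$ modulo $3$. The function
$k^\flat$ is odd and supported in $[-1,1]$. It takes the values
$0,\frac23,-\frac13,0$ at $0,\frac13,\frac23,1$ and is linear in between, so
$\int_0^\infty k^\flat=\frac19$.

Put $\vartheta(z):=9\int_{|z|}^\infty k^\flat$. A change of variables gives
$$9\int_\alpha^\beta\Dil_\ell k^\flat(z)\,\frac{d\ell}\ell
=\frac{\vartheta(z/\beta)-\vartheta(z/\alpha)}z.$$
The function $\vartheta$ is Lipschitz and supported in $[-1,1]$, and
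$\vartheta(0)=1$. Thus the right side differs from
$z^{-1}\chi_{\{\alpha<|z|<\beta\}}$ by
$O(\alpha^{-1}\chi_{[-\alpha,\alpha]}+\beta^{-1}\chi_{[-\beta,\beta]})$. Writing
$\ell=\lambda3^s$ with $1\leq\lambda<3$, we find for $K(y)=1/y$ that
$$C^*_{d,1}f\lesssim Mf+\int_1^3\C[\Dil_{\lambda3^s}k^\flat]f\,\frac{d\lambda}\lambda.$$
Lemma \ref{aver} now gives the Main Theorem for $1/y$, and hence for
$\cot\pi y$.

\subsection{General kernels}\label{genker}

Let $K$ satisfy \eqref{CZ}. Fix an even smooth function $\eta\geq0$ of integral
one, supported in $\{|z|\leq\frac14\}$. Fix an integer
$D\geq\max(8,2\|\nabla\eta\|_1)$ and put $\eta_s:=\Dil_{D^s}\eta$. A
\emph{bump at scale $\ell$} is a function $\Dil_\ell\psi$, where $\psi$ is
supported in the closed unit ball and $\|\psi\|_{C^{0,\tau}}\lesssim1$.

\smallskip
\noindent\textbf{Step 1.} \textsf{Smooth truncations.}
Let $\theta$ be smooth, radial and nonincreasing in $|z|$, equal to $1$ for
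$|z|\leq\frac12$ and to $0$ for $|z|\geq1$. Then
$$K_s(z):=K(z)\big[\theta(D^{-s}z)-\theta(D^{1-s}z)\big]$$
is a bump at scale $D^s$. Since $\theta$ is an average of indicators of balls
centered at $0$, we have $|\int\sum_{s=s_1}^{s_2}K_s|\leq1$. By the size bound
in \eqref{CZ}, replacing a sharp cutoff by a smooth one at a comparable radius
costs $O(Mf)$. Hence $C^*_{d,n}f\lesssim Mf+\C[K_s]f$. By monotone convergence
we may set $K_s:=0$ for $s<s_0$, provided our bounds do not depend on $s_0$.

\smallskip
\noindent\textbf{Step 2.} \textsf{Cancellation in both variables.}
Define $R_s:=0$ for $s<s_0$, and
$$R_s:=K_s+R_{s-1}*\eta_s*\eta_s\qquad(s\geq s_0).$$
By induction, $R_s$ is supported in $\{|z|\leq D^s\}$ and
$|\int R_s|=|\int\sum_{s'\leq s}K_{s'}|\leq1$. For $|z|\leq D^{s-1}$ we have
$\|\eta_s(\cdot-z)-\eta_s\|_1\leq\frac12$, and therefore
$$\|R_s\|_1\leq\|K_s\|_1+\|R_{s-1}*\eta_s\|_1
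\leq\|K_s\|_1+1+\tfrac12\|R_{s-1}\|_1.$$
So $\|R_s\|_1\lesssim1$ for all $s$. The recursion then shows that $R_s$ is a
bump at scale $D^s$. Put
$$\tilde R_s:=\Dil_{D^{-s}}R_{s-1},\qquad
k_s(x,y):=\big[\tilde R_s(x-y)-(\tilde R_s*\eta)(x)\big]\,\eta(y).$$
The function $k_s$ is supported in
$\{|x|\leq\frac38,\ |y|\leq\frac14\}\subset U\times U$, it has integral zero in
each variable, and $\|k_s\|_{C^{0,\tau}}\lesssim1$. Moreover
$k_s^\flat=\tilde R_s-\tilde R_s*\eta*\eta$, which means that
$$\Dil_{D^s}k_s^\flat=K_s+R_{s-1}-R_s.$$
The last two terms telescope, so
$\C[K_s]f\lesssim Mf+\C[\Dil_{D^s}k_s^\flat]f$.

\smallskip
\noindent\textbf{Step 3.} \textsf{Expansion into blocks.}
Split $U$ into cubes of side $D^{-m}$, and let $E_mk_s$ be obtained by averaging
$k_s$ over the products of two such cubes. Then $E_0k_s=0$ and
$\|k_s-E_mk_s\|_\infty\lesssim D^{-m\tau}$, and $E_mk_s$ has integral zero in
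each variable. Thus, for a fixed constant $C$,
$$k_s=\sum_{m\geq1}(E_m-E_{m-1})k_s=C\sum_{m\geq1}D^{-m\tau}k_{s,m},$$
where $k_{s,m}$ is a block of base $D^m$ on $U$. For each $m$, apply Lemma
\ref{aver} with $b=D^m$ and $\ep=\tau/2$ to each residue class of $s$ modulo
$m$. This gives
$$\big\|\C[\Dil_{D^s}k_s^\flat]f\big\|_p
\lesssim\sum_{m\geq1}mD^{-m\tau/2}\|f\|_p\lesssim\|f\|_p,$$
and the Main Theorem follows.

\section{\bf The proof of the main theorem}\label{Pf}

It remains to prove the Model Theorem. Fix a model operator, an exponent
$1<p<\infty$ and a function $f\in L^p(I_0)$. Set
$$q:=\max(p,p'),\qquad u_I(Q):=\av{e^{iQ}f}I.$$

\subsection{A key ingredient: the layers}

Let $\B$ be the family of maximal cubes $B\in\D$ with $\av{|f|^p}B>1$. Their
union $\Omega$ satisfies $|\Omega|\leq\|f\|_p^p$. Let $\G$ be the family of
cubes of $\D$ that are contained in no member of $\B$; we call them
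\emph{good}. The parent of a good cube is good, and each child of a good cube
lies in $\G$ or in $\B$. For $I\in\G$ we have
\begin{equation}\label{good}
|u_I(Q)|\leq\av{|f|}I\leq\av{|f|^p}I^{1/p}\leq1.
\end{equation}

Let $\Pi_\rho z:=z\min(1,\rho/|z|)$ be the nearest point projection of
$\mathbb C$ onto the disc $\{|z|\leq\rho\}$. For
$\delta\in\{\frac12,\frac14,\frac18,\dots\}$ put
$$\phi_\delta:=\Pi_{2\delta}-\Pi_\delta.$$

\begin{obs}\label{phi}
The map $\phi_\delta$ is $2$-Lipschitz, is bounded by $\delta$, and vanishes for
$|z|\leq\delta$. If $|\zeta|=1$ then
$\phi_\delta(\zeta z)=\zeta\phi_\delta(z)$. If $|z|\leq1$ then
$\sum_\delta\phi_\delta(z)=z$.
\end{obs}

\begin{definition}[\textsf{Layer of level $\delta$}]
For $I,L\in\D$ and $Q\in\Q$, define the functions
\begin{align*}
S^\delta_I(Q)&:=\sum_{J\in\ch(I)\cap\G}
\big[\phi_\delta(u_J(Q))-\phi_\delta(u_I(Q))\big]\,S_I\chi_J,\\
\M^\delta_L(Q)&:=\sup_{\alpha<\beta}\,
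\Big|\sum_{I\subseteq L,\ \alpha<\ell(I)\leq\beta}S^\delta_I(Q)\Big|,
\qquad S^\delta_*:=\sup_{Q\in\Q}\M^\delta_{I_0}(Q).
\end{align*}
\end{definition}

Note that $S_I^\delta(Q)=0$ unless $I$ is good. For good $I$, relations
\eqref{block} and \eqref{good} give
$$S_I(e^{iQ}f)=\sum_\delta S^\delta_I(Q)
+\sum_{B\in\ch(I)\cap\B}\big[u_B(Q)-u_I(Q)\big]\,S_I\chi_B.$$
In the last sum $|u_B(Q)-u_I(Q)|\leq2\av{|f|^p}B$, because $\av{|f|^p}B>1$. Every
cube of $\D$ that meets $I_0\setminus\Omega$ is good. Hence, outside $\Omega$,
\begin{equation}\label{split}
S_*f\leq\sum_\delta S^\delta_*+E,\qquad
E:=2\sum_{B\in\B\setminus\{I_0\}}\frac{\chi_{\hat B}}{|\hat B|}\int_B|f|^p,
\end{equation}
and clearly $\|E\|_1\leq2\|f\|_p^p$.

\subsection{Main Proposition; ending the proof}

\begin{mainprop}
For every $2\leq r<\infty$ and every level $\delta$,
$$\int(S_*^\delta)^r\lesssim b^{n+1}\,\delta^{\frac r2-q}\,\|f\|_p^p.$$
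\end{mainprop}

Assume this, and choose $r\geq4q$ with $(n+1)/r\leq\ep$. Then
$$\Big\|\sum_\delta S^\delta_*\Big\|_r
\lesssim b^\ep\|f\|_p^{p/r}\sum_\delta\delta^{1/4}\lesssim b^\ep\|f\|_p^{p/r}.$$
By \eqref{split} and Chebyshev's inequality,
$$|\{S_*f>2b^\ep\}|\leq|\Omega|+|\{E>1\}|
+\Big|\Big\{\sum_\delta S_*^\delta>b^\ep\Big\}\Big|\lesssim\|f\|_p^p.$$
This holds for every $f$. By homogeneity, the sublinear operator $S_*$ is of
weak type $(p,p)$ with constant $O(b^\ep)$. Since $p\in(1,\infty)$ was
arbitrary, Marcinkiewicz interpolation gives the Model Theorem. \qed

\section{\bf Reduction of the main proposition}\label{Red}

Fix $\delta$ and $r$. The first proposition below estimates the layer for one
phase. The second provides a short list of phases with which all others can be
compared.

\begin{prop}[\textsf{Control over a single phase}]\label{one}
For all $Q\in\Q$ and $L\in\D$,
$$\int\M^\delta_L(Q)^r\lesssim\delta^{r/2}\,|L|.$$
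\end{prop}

\begin{prop}[\textsf{A short list of phases}]\label{list}
There is a finite list of pairs $(I_j,Q_j)\in\G\times\Q$ with
$\sum_j|I_j|\leq(4/\delta)^q\|f\|_p^p$ such that, for all $I\in\G$ and $Q\in\Q$,
\begin{equation}\label{cover}
|u_I(Q)|>\delta\quad\Longrightarrow\quad
\sum_{j:\ I_j\supseteq I}\big|\av{e^{i(Q-Q_j)}}I\big|\geq1.
\end{equation}
\end{prop}

\begin{proof}[Proof of the Main Proposition]
Let $L_j$ be the parent of $I_j$, or $L_j:=I_0$ if $I_j$ is the top cube. Let
$\cN:=\sum_j\chi_{L_j}$. We claim that
\begin{equation}\label{pointwise}
(S^\delta_*)^r\lesssim\sum_j\M^\delta_{L_j}(Q_j)^r+b\,\delta^{r/2}\cN
\end{equation}
at every point. By the two propositions, the integral of the right side is
$$\lesssim b\,\delta^{r/2}\sum_j|L_j|\lesssim b^{n+1}\delta^{\frac r2-q}\|f\|_p^p,$$
so it suffices to prove \eqref{pointwise}.

Fix $x$ and $Q$ with $\M^\delta_{I_0}(Q)(x)\neq0$. Let $L$ be the largest cube
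with $S_L^\delta(Q)(x)\neq0$. Since $\phi_\delta(z)=0$ for $|z|\leq\delta$, there
is a good cube $I'$, equal to $L$ or to a child of $L$, with
$|u_{I'}(Q)|>\delta$. If $I_j\supseteq I'$ then $L_j\supseteq L\ni x$. So the sum
in \eqref{cover} for $(I',Q)$ has at most $\cN(x)$ terms, and one of them is at
least $1/\cN(x)$. Fix the corresponding $j$. By Lemma A in the Appendix,
$$\sup_L|\nabla(Q-Q_j)|\lesssim(b\,\cN(x))^d/\ell(L).$$

Put $\zeta:=e^{i(Q-Q_j)(x)}$. Suppose that $x\in I\subseteq L$ and
$\ell(I)=b^{-m}\ell(L)$. On $I$ we have
$|e^{iQ}-\zeta e^{iQ_j}|\lesssim(b\,\cN(x))^d2^{-m}$. By \eqref{good}, the same
bound holds for $|u_J(Q)-\zeta u_J(Q_j)|$ whenever $J\subseteq I$ is good.
Observation \ref{phi} and \eqref{block} now give
\begin{align*}
\big|S^\delta_I(Q)(x)-\zeta S^\delta_I(Q_j)(x)\big|
&\lesssim\min\big\{\delta,\ (b\,\cN(x))^d\,2^{-m}\big\}\\
&\leq\delta^{1/2}\,(b\,\cN(x))^{1/r}\,2^{-m/(dr)}.
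\end{align*}
In the last step we took a geometric mean, with weight $1/(dr)\leq\frac12$ on the
second entry.

Sum over the cubes $I\ni x$ with $\alpha<\ell(I)\leq\min(\beta,\ell(L))$. They
all lie in $L_j$, and cubes larger than $L$ contribute nothing to the sum for
$Q$. Taking the supremum over $\alpha<\beta$, we obtain
$$\M^\delta_{I_0}(Q)(x)\leq\M^\delta_{L_j}(Q_j)(x)
+O\big(\delta^{1/2}(b\,\cN(x))^{1/r}\big).$$
Only the index $j$ on the right depends on $Q$, so \eqref{pointwise} follows.
\end{proof}

\section{\bf The proofs of Propositions 1 and 2}\label{Props}

\subsection{Proof of Proposition \ref{one}}

Write $u_I:=u_I(Q)$. Fix $\rho>0$, and put $\Pi:=\Pi_\rho$ and
$$\Phi(z):=|z|^2-|z-\Pi z|^2.$$
This is Huber's function: it equals $|z|^2$ for $|z|\leq\rho$ and
$2\rho|z|-\rho^2$ otherwise. In particular $0\leq\Phi(z)\leq2\rho|z|$.

Since the disc is convex,
$\operatorname{Re}\big[(z-\Pi z)\overline{(\Pi w-\Pi z)}\big]\leq0$ for all $z,w$.
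Equivalently,
$$|\Pi z-\Pi w|^2\leq|z-\Pi w|^2-|z-\Pi z|^2
=\Phi(z)-\Phi(w)-2\operatorname{Re}\big[(z-w)\overline{\Pi w}\big].$$
Take $z=u_J$ and $w=u_I$, multiply by $|J|$, and sum over $J\in\ch(I)$. The linear
term cancels, because $u_I$ is the mean of the $u_J$. Thus, for $I$ outside the
last generation,
$$\sum_{J\in\ch(I)}|J|\,|\Pi u_J-\Pi u_I|^2
\leq\sum_{J\in\ch(I)}|J|\,\Phi(u_J)-|I|\,\Phi(u_I).$$
When we sum over $I\subseteq L$, the right side telescopes. It is at most
$\sum|J|\Phi(u_J)$, taken over the cubes $J\subseteq L$ of the last generation.
Therefore
\begin{equation}\label{energy}
\sum_{I\subseteq L}\ \sum_{J\in\ch(I)}|J|\,|\Pi_\rho u_J-\Pi_\rho u_I|^2
\leq2\rho\int_L|f|.
\end{equation}

By \eqref{block} and Cauchy--Schwarz,
$$|I|\,\|S^\delta_I(Q)\|_\infty^2
\leq\sum_{J\in\ch(I)}|J|\,|\phi_\delta(u_J)-\phi_\delta(u_I)|^2.$$
If $L$ is good, we use \eqref{energy} with $\rho=\delta$ and $\rho=2\delta$,
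together with \eqref{good}, to get
$$\sum_{I\subseteq L}|I|\,\|S^\delta_I(Q)\|_\infty^2\leq12\,\delta\,|L|.$$
If $L$ is not good, the left side is zero. By Observation \ref{blockobs}, the
John--Nirenberg inequality (Lemma B) applies to $F_I=S_I^\delta(Q)$ with
$A^2=12\delta$. This proves the proposition. \qed

\subsection{Proof of Proposition \ref{list}}

We first truncate $f$; a similar truncation is used in \cite[Lemma 4]{FK2}. Let
$$\Lambda:=(4/\delta)^{1/(p-1)},\qquad g:=f\,\chi_{\{\delta/4<|f|\leq\Lambda\}}.$$
Then $|f-g|\leq\frac\delta4+\frac\delta4|f|^p$. Where $g\neq0$ we have
$|g|^{2-p}\leq(4/\delta)^{q-2}$, by the upper cutoff if $p\leq2$ and by the lower
cutoff if $p\geq2$. Hence
\begin{equation}\label{trunc}
\av{|f-g|}I\leq\delta/2\quad(I\in\G),\qquad
\|g\|_2^2\leq(4/\delta)^{q-2}\|f\|_p^p.
\end{equation}

The selection and counting follow the pattern of Novikoff's bound for the
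perceptron \cite{No}. Start with the empty list. As long as some pair
$(I,Q)\in\G\times\Q$ violates \eqref{cover}, append such a pair with $|I|$
maximal. The set of violating pairs can only shrink, so
$|I_1|\geq|I_2|\geq\cdots$. In particular, if $l<j$, then $I_l$ either contains
$I_j$ or is disjoint from it.

Consider the list after finitely many steps, and let $W:=\sum_j|I_j|$. By
\eqref{trunc} there are unimodular constants $c_j$ with
$c_j\av{e^{iQ_j}g}{I_j}>\delta/2$. Put $h:=\sum_jc_je^{iQ_j}\chi_{I_j}$. Each pair
violated \eqref{cover} when it was appended, so
$$\|h\|_2^2\leq\sum_j|I_j|\Big(1+2\sum_{l<j:\ I_l\supseteq I_j}
\big|\av{e^{i(Q_j-Q_l)}}{I_j}\big|\Big)\leq3W.$$
Consequently
$$\frac\delta2\,W\leq\int gh\leq\|g\|_2\sqrt{3W},$$
and so $W\leq12\,\delta^{-2}\|g\|_2^2\leq(4/\delta)^q\|f\|_p^p$. The measures of
the cubes in $\D$ are bounded below, so the process stops. The final list
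satisfies \eqref{cover}. \qed

\section{\bf Remarks}\label{Rem}

1) In the Model Theorem, the polynomial nature of the phases enters only through
Lemma A. The exponent $d$ in that lemma could be replaced by any fixed power.
This is why the proof has the same length for all degrees, including the
Carleson--Hunt case $d=1$.

\medskip
2) The layers depend nonlinearly on $f$. This does no harm, since they serve only
to prove a distributional inequality for one fixed $f$. Interpolation is applied
to the sublinear operator $S_*$.

\medskip
3) The earlier proofs also give results beyond the Main Theorem, which we do not
claim. Lie \cite{Lie} reaches the strong $L^2$ bound without interpolation. The
papers \cite{ZK} and \cite{BDJST} allow kernels that are not of convolution type.
The papers \cite{FK1} and \cite{FK2} contain discrete and variational estimates,
and good dependence of the constants on $d$ and $p$.

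\section{\bf Appendix: two classical lemmas}

We quote van der Corput's estimate in the following form
\cite[Proposition 2.1]{SW}. If $P(y)=\sum_{|\gamma|\leq d}a_\gamma y^\gamma$ has
real coefficients, then
\begin{equation}\label{vdc}
\Big|\int_Ue^{iP}\Big|\leq c(d,n)\Big(\sum_{\gamma\neq0}|a_\gamma|\Big)^{-1/d}.
\end{equation}
The reference treats convex subsets of the unit ball, and \eqref{vdc} follows by
a fixed dilation.

\begin{lemA}
Let $I\subseteq L$ be cubes with $\ell(L)\leq b\,\ell(I)$, and let $P\in\Q$. If
$|\av{e^{iP}}I|\geq1/N$ for some $N\geq1$, then
$\sup_L|\nabla P|\lesssim(bN)^d/\ell(L)$.
\end{lemA}

\begin{proof}
After a translation and a dilation, $I=U$. Then $\ell(L)\leq b$ and
$L\subseteq[-b,b]^n$. By \eqref{vdc}, the nonconstant coefficients of $P$ are
$O(N^d)$. So on $L$ we have
$|\nabla P|\lesssim N^db^{d-1}\leq(bN)^d/\ell(L)$.
\end{proof}

The second lemma is the John--Nirenberg inequality. We include the usual proof to
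show that the constant does not depend on $b$.

\begin{lemB}
For $I\in\D$, let $F_I$ be supported on $I$, have integral zero and be constant
on the children of $I$, with $F_I=0$ in the last generation. Suppose that $A>0$
and
$$\sum_{I\subseteq L}|I|\,\|F_I\|_\infty^2\leq A^2|L|\qquad\text{for all }L\in\D.$$
Then, for all $L\in\D$ and $1\leq r<\infty$,
$$\int\sup_{\alpha<\beta}\Big|\sum_{I\subseteq L,\ \alpha<\ell(I)\leq\beta}F_I\Big|^r
\lesssim A^r|L|.$$
\end{lemB}

\begin{proof}
The supremum of the absolute values is at most $2H^*_L$, where
$$H_L^*:=\sup_\alpha\Big|\sum_{I\subseteq L,\ \ell(I)>\alpha}F_I\Big|.$$
Let $H:=\sum_{I\subseteq L}F_I$. The $F_I$ are orthogonal, so
$\|H\|_2^2\leq A^2|L|$. On a cube $J\subseteq L$ of $\D$, the partial sum over
$\ell(I)>\ell(J)$ equals $\av HJ$.

Consider the maximal such cubes $J$ with $|\av HJ|>2A$. Their total measure is at
most $\|H\|_2^2/(4A^2)\leq|L|/4$. They differ from $L$, and they satisfy
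$|\av HJ|\leq3A$ because $\|F_{\hat J}\|_\infty\leq A$. Hence
$H_L^*\leq3A+\sum_JH^*_J$, where $H_J^*$ is supported on $J$. Induction on $m$
gives $|\{H^*_L>3mA\}|\leq4^{-m}|L|$ for all $L\in\D$ and all integers $m\geq0$.
The lemma follows by integration.
\end{proof}

\end{document}
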